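\documentclass[10pt]{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathrm{T}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SHs}{\mathcal{SH}_{S^1}}
\newcommand{\HI}{\mathrm{HI}}
\newcommand{\Smk}{\mathcal{S}m_k}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\pist}{\underline{\pi}^{\mathrm{st}}_0}
\newcommand{\Ztr}{\mathbb{Z}_{\mathrm{tr}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
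\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\NS}{\mathrm{NS}}

\begin{document}

\title{Transfers and conservativity in effective motivic categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
	We prove that over a perfect field $\Gm$-stabilization is conservative on bounded below motivic $S^1$-spectra after a single Tate twist, as predicted by Bachmann and Yakerson. In particular, a morphism of pointed motivic spaces is a stable equivalence if and only if its $\Gm$-suspension is an isomorphism on $\A^1$-homology. We also show that the conjecture on hearts from which this was expected to follow is false, and so is Morel's conjecture on transfers for contracted sheaves. Both fail over every field of characteristic zero and over every finite field. The only obstruction comes from separable quadratic extensions.
\end{abstract}

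\maketitle

\section{Introduction}

Ananyevskiy \cite{An21} proved that the stable $\A^1$-derived category has no normalized Thom isomorphisms for oriented vector bundles. His obstruction lies in a first homology sheaf. In degree zero there is no such obstruction, even before $\Gm$ is inverted: every strictly $\A^1$-invariant sheaf $M$ has Thom isomorphisms (Lemma~\ref{lem:thom}). They give transfers on the contraction $M_{-1}$, and transfers are what distinguishes the homotopy sheaves of motivic spectra among all strictly $\A^1$-invariant sheaves. This suggests that, in degree zero, one Tate twist should be as good as infinitely many.

This expectation has three precise forms. Let $k$ be a perfect field and let $\SHs(k)(n)$ be the localizing subcategory of motivic $S^1$-spectra generated by the objects $\Gm^{\wedge n}\wedge X_+$ with $X$ smooth.
\begin{itemize}
	\item[(A)] \cite[Remark~4.31]{Mor12} For every strictly $\A^1$-invariant sheaf $M$, the normalized Bass--Tate transfers on $M_{-1}$ along finite field extensions do not depend on the choice of generators.
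	\item[(B)] \cite[Conjecture~1.1]{BY20} For every $n\ge 1$, stabilization induces an equivalence of hearts $\SHs(k)(n)^{\heartsuit}\simeq \SH(k)^{\mathrm{eff}\heartsuit}$.
	\item[(C)] \cite[Section~1]{BY20} The stabilization functor $\sigma\colon \SHs(k)\to \SH(k)$ is conservative on bounded below objects of $\SHs(k)(1)$.
\end{itemize}
Bachmann and Yakerson proposed (B) as a way to prove (C), and showed that the right adjoint in (B) is fully faithful. Morel proved the analogue of (A) for $M_{-2}$ \cite[Theorem~4.27]{Mor12}. Statement (B) for $n\ge 2$, and with it conservativity after two twists, follows from the work of Bachmann \cite{Ba23} and Feld \cite{Fe21}. To our knowledge the case of one twist has remained open. We show that (C) is true, while (A) and (B) are false.

\begin{theorem}[Theorem~\ref{thm:conservative}]
	Let $E\in\SHs(k)(1)$ be bounded below. Then $E$ is connective if and only if $\sigma E$ is connective. In particular, \textup{(C)} holds over every perfect field.
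\end{theorem}

\begin{corollary}[Corollary~\ref{cor:spaces}]
	For a morphism $f$ of pointed motivic spaces the following are equivalent:
	\begin{enumerate}
		\item $\Sigma^\infty_\T f$ is an isomorphism in $\SH(k)$,
		\item $\Gm\wedge f$ induces an isomorphism on unstable $\A^1$-homology sheaves,
		\item $S^1\wedge \PP^1\wedge f$ is an $\A^1$-weak equivalence.
	\end{enumerate}
	For $\A^1$-connected spaces one may replace $S^1\wedge\PP^1$ by $\PP^1$.
\end{corollary}

\noindent The twist cannot be dropped (Remark~\ref{rem:weight0}). The theorem rests on an exact description of what stabilization does to the zeroth homotopy sheaf. We call a sheaf \textit{balanced} if it satisfies (A) for separable quadratic extensions.

\begin{theorem}[Theorem~\ref{thm:pi0} and Corollary~\ref{cor:hearts}]
	Let $E\in\SHs(k)(1)$ be connective. Then $\upi_0(\sigma E)_0$ is the largest balanced quotient of $\upi_0(E)$. Consequently, $\SH(k)^{\mathrm{eff}\heartsuit}$ is the full subcategory of $\SHs(k)(1)^\heartsuit$ of objects with balanced $\upi_0$, and a sheaf satisfies \textup{(A)} if and only if it is balanced.
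\end{theorem}

\begin{theorem}[Theorems~\ref{thm:torus} and~\ref{thm:curve}]
	Suppose that $k$ has characteristic zero or admits a finite extension of even degree. Then there is a strictly $\A^1$-invariant sheaf on $\Smk$ which is not balanced. Hence \textup{(A)} fails over $k$, and so does \textup{(B)} for $n=1$.
\end{theorem}

\noindent We do not decide (A) and (B) over the remaining fields, such as $\overline{\mathbb{F}}_p$. The counterexamples also affect two statements in the literature, see Remark~\ref{rem:literature}.

For the positive results we use the description of stable homotopy sheaves by framed correspondences \cite{GP21,EHKSY21}, and the fact, proved in \cite{EHKSY21}, that these are parametrized by smooth Hilbert schemes. Because of smoothness it is enough to define a transfer for the generic correspondence and to check that it is unramified in codimension one. The only degeneration that matters there is the collision of two points, and this is where quadratic extensions enter. The argument also gives a new proof of (B) for $n\ge 2$, and does not use \cite{Ba23,Fe21}.

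Section~\ref{sec:prelim} recalls the facts we need about strictly $\A^1$-invariant sheaves. In Section~\ref{sec:transfers} we introduce transfers and balanced sheaves. Section~\ref{sec:stab} contains the positive results and Section~\ref{sec:examples} the counterexamples.

We use the following notation.

\begin{tabular}{l|l}
	$k$ & a perfect field; all other fields are finitely generated over $k$\\
	$\Smk$ & the category of smooth $k$-schemes\\
	$\SHs(k)$, $\SH(k)$ & the $\infty$-categories of motivic $S^1$-spectra and $\T$-spectra\\
	$\sigma$, $\omega$ & the functor $\SHs(k)\to\SH(k)$ and its right adjoint\\
	$\HI(k)$ & the category of strictly $\A^1$-invariant Nisnevich sheaves\\
	$\Gm$, $\T$ & $\A^1-0$ pointed at $1$, and $\A^1/\Gm$
\end{tabular}

\section{Preliminaries on strictly $\A^1$-invariant sheaves}\label{sec:prelim}

We omit $\Sigma^\infty_{S^1}$ from the notation and extend sheaves to essentially smooth schemes by continuity. The following facts are standard, see \cite[Sections~4 and~5]{Mor04} and \cite{Mor05}.
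\begin{itemize}
	\item The homotopy sheaves $\upi_i$ define a non-degenerate $t$-structure on $\SHs(k)$ with heart $\HI(k)$. Its connective part is generated under colimits by the objects $X_+$ with $X$ smooth and affine. The functor $\sigma$ is right $t$-exact. The functors $\omega$ and $\Omega_{\Gm}$ are $t$-exact and preserve colimits, and $\Omega_{\Gm}$ restricts to the contraction $M\mapsto M_{-1}$ on the heart.
	\item Every $M\in\HI(k)$ is unramified: for connected $X\in\Smk$ one has $M(X)=\bigcap_{x\in X^{(1)}}M(\mathcal{O}_{X,x})$ inside $M(k(X))$. Evaluation on a field is an exact functor.
\end{itemize}
Scaling a coordinate of $\T^{\wedge n}$ by a unit $c$ defines an automorphism $\langle c\rangle$ of $M_{-n}$. For $n=1$ it is given by
\begin{equation}\label{eq:action}
	(\langle c\rangle m)(a)=m(ca)-m(c),\qquad a\in\Gm.
\end{equation}
This makes $M_{-n}$ a module over the Grothendieck--Witt sheaf \cite[Lemma~3.49]{Mor12}.

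\begin{definition}
	For connective $E\in\SHs(k)$ we put $\pist(E)=\upi_0(\omega\sigma E)$ and denote by
	\[
	\iota_E\colon \upi_0(E)\to\pist(E)
	\]
	the canonical morphism. A sheaf in $\HI(k)$ is \textit{stable} if it has the form $\omega A$ with $A\in\SH(k)^\heartsuit$.
\end{definition}

The sheaves $\pist(E)$ are stable. Both $\upi_0$ and $\pist$ preserve colimits of connective objects.

\begin{lemma}\label{lem:cells}
	For $E\in\SHs(k)(n)$ the following are equivalent:
	\begin{enumerate}
		\item $E$ is connective,
		\item $\Omega^n_{\Gm}E$ is connective,
		\item $E$ is built by colimits from the objects $\Gm^{\wedge n}\wedge X_+$ with $X$ smooth and affine.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Only $(2)\Rightarrow(3)$ needs a proof. The functor $\Omega^n_{\Gm}\colon\SHs(k)(n)\to\SHs(k)$ is conservative and preserves colimits. Hence $E$ is the colimit of its bar resolution, whose terms are $(\Sigma^n_{\Gm}\Omega^n_{\Gm})^{j}E$ with $j\ge 1$. Each term is the $n$-fold $\Gm$-suspension of a connective object.
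\end{proof}

\begin{lemma}\label{lem:thom}
	Let $M\in\HI(k)$ and let $Z\subset W$ be a closed embedding of smooth schemes of codimension $n\ge 1$. Then $H^i_Z(W,M)=0$ for $i<n$, and a trivialization of $\det N_{Z/W}$ determines an isomorphism
	\[
	M_{-n}(Z)\cong H^n_Z(W,M)
	\]
	which is natural in $M$ and under transversal pullback. Multiplying the trivialization by a unit $c$ composes the isomorphism with $\langle c\rangle$.
\end{lemma}
\begin{proof}
	If the normal bundle is trivialized, homotopy purity \cite{MV99} gives $H^i_Z(W,M)\cong H^{i-n}(Z,M_{-n})$. This proves the vanishing, and shows that $H^n_Z$ is a Zariski sheaf on $Z$. A matrix of determinant one is locally a product of elementary matrices, so it acts trivially by homotopy invariance. Thus the local isomorphisms glue.
\end{proof}

\section{Transfers and balanced sheaves}\label{sec:transfers}

In this section $M\in\HI(k)$, and $\pi\colon Z\to U$ is a finite \'etale morphism of essentially smooth schemes.

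\begin{definition}
	Let $w\in\mathcal{O}(Z)$ be a \textit{generator}, i.e.\ a function that embeds $Z$ into $\A^1_U$. The coordinate $t$ of $\A^1$ trivializes the normal bundle, so $m\in M_{-1}(Z)$ defines a class $c(w,m)\in H^1_{w(Z)}(\A^1_U,M)$. The \textit{transfer} $\tau_w(m)$ is its image in
	\[
	H^1(\PP^1_U,\infty_U;M)\cong M_{-1}(U).
	\]
\end{definition}

For a separable field extension this is the transfer in (A). It is natural in $U$ and $M$, additive for disjoint unions, and equal to the identity when $Z=U$. Translating and scaling $\PP^1$ we get
\begin{equation}\label{eq:scaling}
	\tau_{a+bw}=\langle b\rangle\circ\tau_w\circ\langle b\rangle,\qquad a\in\mathcal{O}(U),\ b\in\mathcal{O}(U)^*.
\end{equation}

\begin{definition}
	The sheaf $M$ is \textit{balanced} if for every separable quadratic field extension $L/F$ the homomorphism $\tau_w\colon M_{-1}(L)\to M_{-1}(F)$ does not depend on the generator $w$. By \eqref{eq:scaling}, this means that $\tau_w$ commutes with $\langle b\rangle$ for all $b\in F^*$.
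\end{definition}

\begin{lemma}\label{lem:balanced}
	\begin{enumerate}
		\item Subsheaves and quotients of balanced sheaves are balanced.
		\item If $M\to M'$ induces an isomorphism $M_{-1}\cong M'_{-1}$, then $M$ is balanced if and only if $M'$ is.
		\item Stable sheaves are balanced.
		\item If $M_{-2}=0$ then $M$ is balanced.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Items (1) and (2) follow from the naturality of $\tau_w$ and the exactness of $M\mapsto M_{-1}(F)$.
	
	In (3), $\tau_w$ is induced by a morphism in $\SH(F)$, while $\langle b\rangle$ is induced by an endomorphism of the unit object of $\SH(F)$. Hence they commute.
	
	In (4) we have $M_{-1}(\mathbb{G}_{m,F})=M_{-1}(F)$, so the section $b\mapsto\tau_{bw}(m)$ is constant.
\end{proof}

\begin{definition}\label{def:defect}
	Suppose that $\pi$ has degree two, and let $w$ be a generator and $m\in M_{-1}(Z)$. Let $(b,t)$ be the coordinates on $\A^2_U$, let $O$ be the zero section, and let $D\subset\A^2_U$ be the image of $\A^1_Z$ under $b\mapsto(b,bw)$. Since $bw$ is a generator over $b\ne 0$, we have a class $c(bw,m)\in H^1_{D-O}(\A^2_U-O,M)$. Its boundary
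	\[
	\delta(w,m)\in H^2_O(\A^2_U,M)\cong M_{-2}(U)
	\]
	is called the \textit{defect}.
\end{definition}

\begin{lemma}\label{lem:defect}
	The sheaf $M$ is balanced if and only if all its defects vanish. In this case, for $Z,w,m$ as above and every $b\in\mathcal{O}(U)$, the class $c(bw,m)$ defined over $\{b\ne0\}$ extends to a class in $H^1_{(bw)(Z)}(\A^1_U,M)$.
\end{lemma}
\begin{proof}
	The embedding $\infty\to\PP^1-0$ is an $\A^1$-equivalence, so enlarging the support gives an isomorphism
	\[
	H^2_O(\A^2_U,M)\cong H^2_{\{b=0\}}(\A^1_U\times\PP^1,\A^1_U\times\infty;M).
	\]
	It takes $\delta(w,m)$ to the residue at $b=0$ of $\tau_{bw}(m)\in M_{-1}(U\times\Gm)$. This residue vanishes if and only if $\tau_{bw}(m)$ is constant in $b$. Vanishing can be checked at the generic points of $U$, and for split $Z$ the transfer is the sum map. This proves the first claim.
	
	If $\delta(w,m)=0$, then $c(bw,m)$ extends to a class in $H^1_D(\A^2_U,M)$. Pulling it back along $b\colon U\to\A^1_U$ gives the second claim.
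\end{proof}

The next construction is a cubical form of the classes coming from the homotopy coniveau tower, which were studied in \cite{Le11} and \cite{BY20}.

\begin{definition}\label{def:rho}
	Let $n\ge 1$, let $m\in M_{-n}(Z)$, and let $u\colon Z\to\Gm^n$ be a morphism such that $(\pi,u)$ is a closed embedding. Let $\Gamma\subset Z\times\A^n$ be given by the equations
	\begin{equation}\label{eq:g}
		g_i=1+s_i(u_i-1)=0,\qquad 1\le i\le n,
	\end{equation}
	where the $s_i$ are the coordinates on $\A^n$. The projection identifies $\Gamma$ with the open subscheme of $Z$ where all $u_i\ne1$. The \'etale morphism $Z\times\A^n\to U\times\A^n$ embeds $\Gamma$ as a closed subscheme, and the $g_i$ trivialize its normal bundle. Thus $m$ defines a class in $H^n_\Gamma(U\times\A^n,M)$.
	
	Put $\square=\A^1/\{0,1\}\simeq S^1$. Since $\Gamma$ does not meet the hyperplanes $s_i=0$ and $s_i=1$, this class has an image
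	\[
	\rho(Z,u,m)\in H^n(U_+\wedge\square^{\wedge n},M)\cong M(U).
	\]
\end{definition}

The element $\rho$ is natural in $U$ and $M$, and additive for disjoint unions. The morphism
\[
\square\wedge\Gm=(\A^1\wedge\Gm)/\Gm\to\A^1/\Gm,\qquad (s,u)\mapsto 1+s(u-1),
\]
is an $\A^1$-equivalence, since it is the identity on $\Gm$ and both numerators are contractible. We use it to identify $\T$ with $S^1\wedge\Gm$. Then by construction
\begin{equation}\label{eq:normalization}
	\rho(U,u,m)=u^*m,
\end{equation}
where $u^*m$ is the restriction of $m\in M_{-n}(U)\subset M(U\times\Gm^n)$ to the graph of $u$.

\begin{lemma}\label{lem:stable_rho}
	If $M$ is stable then $\rho(Z,u,m)=\Tr_{Z/U}(u^*m)$, where $\Tr$ is the finite \'etale transfer.
\end{lemma}
\begin{proof}
	The transfer is a morphism of sheaves $\pi_*\pi^*M\to M$ on smooth $U$-schemes. It is additive in $Z$ and is the identity for $Z=U$. Since $\pi_*$ is exact, the transfer acts compatibly on cohomology with supports and on relative cohomology.
	
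	We claim that $\Tr\colon H^n_\Gamma(Z\times\A^n,M)\to H^n_\Gamma(U\times\A^n,M)$ is inverse to the excision isomorphism. Indeed, after pullback to $Z\times\A^n$ the covering splits into the diagonal and its complement, and near $\Gamma$ only the diagonal contributes. The lemma now follows from \eqref{eq:normalization}, applied over $Z$.
\end{proof}

\section{Zeroth homotopy sheaves and conservativity}\label{sec:stab}

\begin{definition}
	Let $Y\in\Smk$ be affine. The \textit{framed Hilbert scheme} $H_N(Y)$ represents the functor taking $U$ to the set of triples $(Z,\phi,y)$, where
	\begin{itemize}
		\item $Z\subset\A^N_U$ is a closed subscheme which is finite and syntomic over $U$,
		\item $\phi=(\phi_1,\dots,\phi_N)$ is a basis of its conormal sheaf,
		\item $y\colon Z\to Y$ is a morphism.
	\end{itemize}
	We denote by $d\phi$ the Jacobian matrix of $\phi$ with respect to the coordinates of $\A^N$, and put $J=\det d\phi\in\mathcal{O}(Z)$. Adding a coordinate and its equation gives a morphism $H_N(Y)\to H_{N+1}(Y)$ which preserves $Z$, $y$ and $J$.
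\end{definition}

We need the following results, see \cite[Corollary~2.3.27, Section~3.5, Theorem~5.1.5]{EHKSY21} and \cite{GP21}. The schemes $H_N(Y)$ exist and are smooth. Their colimit is motivically equivalent to the presheaf $h^{\mathrm{fr}}(Y)$ of framed correspondences, which is a commutative monoid under disjoint union. The motivic localization of the group completion of $h^{\mathrm{fr}}(Y)$ is $\Omega^\infty_\T\Sigma^\infty_\T Y_+$.

A sheaf $M\in\HI(k)$ is a discrete motivically local group. Hence morphisms $\pist(Y_+)\to M$ correspond to compatible families $r_N\in M(H_N(Y))$ which are additive, in the sense that the induced morphism $h^{\mathrm{fr}}(Y)\to M$ is a morphism of monoids.

\begin{lemma}\label{lem:hilb}
	The universal subscheme $Z\to H_N(Y)$ is smooth over $k$. It is \'etale over a dense open subset of $H_N(Y)$. Outside a closed subset of $H_N(Y)$ of codimension at least two, its geometric fibers embed into $\A^1$.
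\end{lemma}
\begin{proof}
	We show that $d\phi\colon Z\to\mathrm{Mat}_{N\times N}$ is smooth. Let $A'\to A$ be a surjection of artinian local $k$-algebras. An $A$-point of $Z$ is a triple $(Z_A,\phi,y)$ together with a point $z\in Z_A(A)$. Represent the $\phi_i$ by polynomials $p_i$. By Nakayama's lemma, $Z_A$ is open and closed in their zero scheme.
	
	Lift $z$ to $z'\in\A^N(A')$. Lifting the Taylor coefficients at $z$, we find lifts $p'_i$ that vanish at $z'$ and whose Jacobian matrix at $z'$ is any prescribed lift of $d\phi(z)$. The part of their zero scheme lying over $Z_A$ is finite and syntomic over $A'$, and is framed by the $p_i'$. The morphism $y$ lifts because $Y$ is smooth. So $d\phi$ is smooth.
	
	It follows that $Z$ is smooth, and that the locus where $d\phi$ has corank at least $e$ has codimension $e^2$ in $Z$. Since $Z\to H_N(Y)$ is finite and flat, the image of this locus has the same codimension. The cases $e=1$ and $e=2$ give the lemma, because a finite scheme over an algebraically closed field embeds into $\A^1$ if its tangent spaces have dimension at most one.
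\end{proof}

Now fix $n\ge1$ and a smooth affine scheme $X$. Put $Y=\Gm^n\times X$ and $H=H_N(Y)$, with universal morphisms $\pi\colon Z\to H$ and $(u,f)\colon Z\to\Gm^n\times X$. Let $H'\subset H$ be the largest open subset over which $(\pi,u)$ is a closed embedding, and let $H''\subset H'$ be the open subset over which $\pi$ is also \'etale.

Forgetting $u$ makes $H$ an open subscheme of a vector bundle over $H_N(X)$, namely the bundle of $n$-tuples of functions on the universal subscheme. By Lemma~\ref{lem:hilb}, $H''$ is dense, and $H'$ contains the generic point of the fiber over every point of $H_N(X)$ of codimension one. Over a geometric generic point of $H_N(X)$ the fiber is $(\Gm^n)^d$, and the complement of $H'$ is the union of the diagonals. We conclude:
\begin{itemize}
	\item[$(*)$] If $n\ge2$, then $H'$ contains all points of codimension one. If $n=1$ and $h\in H-H'$ has codimension one, then the fiber $Z_h$ is \'etale, $u$ does not take the value $1$ on it, and $u$ identifies exactly one pair of its geometric points.
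\end{itemize}

\begin{lemma}\label{lem:extension}
	Let $M\in\HI(k)$ and $\mu\in M_{-n}(X)$. Suppose that $n\ge2$ or that $M$ is balanced. Then the element
	\[
	r_N=\rho(Z,u,\langle J\rangle f^*\mu)\in M(H'')
	\]
	extends to $H$.
\end{lemma}
\begin{proof}
	We first extend it to $H'$. Define $\Gamma\subset Z\times\A^n$ over $H'$ by \eqref{eq:g}. It is isomorphic to an open subscheme of $Z$, hence smooth, and $\pi$ embeds it into $H'\times\A^n$ as a closed subscheme. Consider the morphism
	\[
	d\pi\colon\mathcal{O}_\Gamma^{\,n}\cong N_{\Gamma/Z\times\A^n}\to N_{\Gamma/H'\times\A^n}.
	\]
	Its determinant and the function $J$ generate the same ideal, namely the zeroth Fitting ideal of $\Omega_{Z/H}$. Thus $J^{-1}\det d\pi$ trivializes $\det N_{\Gamma/H'\times\A^n}$. By Lemma~\ref{lem:thom}, the section $f^*\mu$ defines a class in $H^n_\Gamma(H'\times\A^n,M)$. As in Definition~\ref{def:rho} we get an element of $M(H')$, and it restricts to $r_N$.
	
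	Since $M$ is unramified, $(*)$ finishes the proof for $n\ge2$. Let $n=1$ and let $h\in H-H'$ have codimension one. By excision it suffices to extend $r_N$ to $U=\Spec\mathcal{O}^h_{H,h}$. By $(*)$, the scheme $Z_U$ is \'etale over $U$ and $Z_U=Z_1\sqcup Z_2$, where $Z_1$ has degree two and $u$ is a generator on $Z_2$. Put $m=\langle J\rangle f^*\mu\in M_{-1}(Z_U)$. The summand $\rho(Z_2,u,m)$ is defined on all of $U$, so it remains to extend $\rho(Z_1,u,m)$.
	
	Choose a generator $w$ of $Z_1$ and write $u=a+bw$ with $a,b\in\mathcal{O}(U)$. The function $t=1-a-1/s$ identifies the open subscheme $\{s\neq0\}$ of $\A^1_U$ with the open subscheme $\{t\ne1-a\}$, and
	\[
	1+s(u-1)=-s\,(t-bw).
	\]
	On $\Gamma$ we have $-s=(u-1)^{-1}$, and $u-1$ is a unit on $Z_1$. Hence, over the generic point of $U$, the class with support which defines $\rho(Z_1,u,m)$ is $c(bw,\langle u-1\rangle m)$. By Lemma~\ref{lem:defect} it extends over $U$ to a class supported on the image of $bw$. In the coordinate $s$ this support is the image of $\Gamma$, which is closed in $\A^1_U$ and disjoint from $s=0$ and $s=1$. So the extended class defines the required element of $M(U)$.
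\end{proof}

\begin{theorem}\label{thm:pi0}
	Let $n\ge1$ and let $E\in\SHs(k)(n)$ be connective. Then
	\begin{enumerate}
		\item $\iota_E\colon\upi_0(E)\to\pist(E)$ is surjective,
		\item if $n\ge2$ then $\iota_E$ is an isomorphism,
		\item every morphism from $\upi_0(E)$ to a balanced sheaf factors through $\iota_E$.
	\end{enumerate}
	In particular, $\pist(E)$ is the largest balanced quotient of $\upi_0(E)$.
\end{theorem}
\begin{proof}
	We have to show that
	\[
	\mathrm{Hom}(\pist(E),M)\to\mathrm{Hom}(\upi_0(E),M)
	\]
	is injective for every $M\in\HI(k)$, and bijective if $n\ge2$ or $M$ is balanced. Both properties are preserved by colimits in $E$. By Lemma~\ref{lem:cells} we may assume that $E=\Gm^{\wedge n}\wedge X_+$ with $X$ affine. This is a direct summand of $Y_+$.
	
	\textit{Existence of a factorization.} Suppose that $n\ge2$ or that $M$ is balanced. A morphism $\upi_0(E)\to M$ is an element $\mu\in M_{-n}(X)$, and Lemma~\ref{lem:extension} gives elements $r_N\in M(H_N(Y))$. They are compatible as $N$ varies, because they are compatible on the dense open subsets $H''$.
	
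	Additivity is an equality in $M(H\times H)$ for every $N\geq 1$, so it can also be checked on a dense open subset. Consider the pairs in $H''\times H''$ for which the two subschemes of $\A^N$ are disjoint and have disjoint images in $\Gm^n$. They form a dense open subset, as one sees by moving the second member with the connected group $\A^N\times\Gm^n$. For such a pair the sum is represented by the union, which lies in $H''$. So the equality follows from the additivity of $\rho$.
	
	We obtain a morphism $\pist(Y_+)\to M$. Its restriction to $Y\subset H_0(Y)$ is $\mu$ by \eqref{eq:normalization}. Restricting it to the summand $\pist(E)$ gives the factorization.
	
	\textit{Surjectivity of $\iota_E$.} A morphism out of $\pist(E)$ is determined by its values on the classes of the universal framed correspondences. The cokernel of $\iota_E$ is unramified. So it suffices to show that, at each generic point $\Spec K$ of $H$, this class lies in the image of $\iota_E$.
	
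	At such a point $Z=\Spec L$ is \'etale over $K$. The class is the composite of $(u,f)$ with the collapse map of the framed embedding. The collapse map is a morphism from the sphere spectrum to $\Sigma^\infty_\T Z_+$ in $\SH(K)$ \cite{EHKSY20}. Since $Z$ is self-dual, this morphism is the transfer twisted by an endomorphism of the sphere spectrum over $L$. By Morel's theorem \cite{Mor12} such an endomorphism is an element $\gamma\in\GW(L)$.
	
	Let $\mu\in\upi_0(E)_{-n}(X)$ be the tautological element. Using Lemma~\ref{lem:stable_rho} and the naturality of $\rho$, we find that the class equals
	\[
	\Tr_{L/K}\bigl(u^*(\gamma\cdot f^*\iota_E\mu)\bigr)=\rho(Z,u,\gamma\cdot f^*\iota_E\mu)=\iota_E\,\rho(Z,u,\gamma\cdot f^*\mu).
	\]
	The last assertion of the theorem follows from Lemma~\ref{lem:balanced}(3).
\end{proof}

\begin{theorem}\label{thm:conservative}
	Let $E\in\SHs(k)(1)$ be bounded below. Then $E$ is connective if and only if $\sigma E$ is connective. In particular, $\sigma E=0$ implies $E=0$.
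\end{theorem}
\begin{proof}
	After a shift, it suffices to show that if $E$ is connective and $\pist(E)=0$, then $M=\upi_0(E)$ is zero. By Theorem~\ref{thm:pi0}(3), $M$ has no nonzero balanced quotient. Consider the counit
	\[
	\varepsilon\colon\upi_0(\Gm^{\wedge2}\wedge M_{-2})\to M.
	\]
	Its double contraction is split surjective, so its cokernel is balanced by Lemma~\ref{lem:balanced}(4). Hence $\varepsilon$ is surjective. The source of $\varepsilon$ is stable by Theorem~\ref{thm:pi0}(2). Therefore $M$ itself is balanced by Lemma~\ref{lem:balanced}(1) and~(3), and so $M=0$.
\end{proof}

\begin{corollary}\label{cor:spaces}
	For a morphism $f$ of pointed motivic spaces the following are equivalent:
	\begin{enumerate}
		\item $\Sigma^\infty_\T f$ is an isomorphism in $\SH(k)$,
		\item $\Gm\wedge f$ induces an isomorphism on unstable $\A^1$-homology sheaves,
		\item $S^1\wedge \PP^1\wedge f$ is an $\A^1$-weak equivalence.
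	\end{enumerate}
	For $\A^1$-connected spaces one may replace $S^1\wedge\PP^1$ by $\PP^1$.
\end{corollary}
\begin{proof}
	Let $E\in\SHs(k)(1)$ be the cone of $\Gm\wedge f$. It is connective, and we claim that each condition is equivalent to $E=0$. For (1) this is Theorem~\ref{thm:conservative}. For (2) it is the Hurewicz theorem. For (3) and its variant it holds because $\Sigma^\infty_{S^1}$ is conservative on $\A^1$-simply connected spaces \cite[Corollary~2.23]{WW19}.
\end{proof}

\begin{remark}\label{rem:weight0}
	Theorem~\ref{thm:conservative} fails without the twist. Let $k=\mathbb{F}_q$ and $X=\Spec\mathbb{F}_{q^2}\sqcup\Spec\mathbb{F}_{q^3}$. Let $E$ be the cone of $\check{C}(X)_+\to S^0$, where $\check C(X)$ is the \v{C}ech nerve, so that $E\wedge X_+=0$. The difference of the two trace forms has rank one and is therefore a unit of $\GW(k)$. Thus the sphere spectrum is a retract of $\Sigma^\infty_\T X_+$, and $\sigma E=0$.
	
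	On the other hand, for connected $U$ put $M(U)=\Z$ if $X(U)=\emptyset$, and $M(U)=0$ otherwise. This presheaf is birational and $\A^1$-invariant, so it belongs to $\HI(k)$. The section $1\in M(k)$ defines a nonzero morphism $E\to M$.
\end{remark}

The $t$-structure on $\SHs(k)(n)$ in (B) is the one generated by the objects $\Gm^{\wedge n}\wedge X_+$, and the functor is induced by $\sigma_n=\Sigma^{-n}_{\Gm}\sigma$. We denote its right adjoint by $\omega_n$.

\begin{corollary}\label{cor:hearts}
	\begin{enumerate}
		\item For $n\ge2$ the functor $\omega_n\colon\SH(k)^{\mathrm{eff}\heartsuit}\to\SHs(k)(n)^\heartsuit$ is an equivalence. For $n=1$ it is an equivalence onto the subcategory of objects $E$ with $\upi_0(E)$ balanced.
		\item A sheaf $M\in\HI(k)$ satisfies \textup{(A)} if and only if it is balanced.
		\item Each of \textup{(A)} and \textup{(B)} holds over $k$ if and only if all sheaves in $\HI(k)$ are balanced.
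	\end{enumerate}
\end{corollary}
\begin{proof}
	The functor $\Omega^n_{\Gm}$ is conservative on $\SHs(k)(n)$, and it is $t$-exact by Lemma~\ref{lem:cells}. The functor $\omega=\Omega^n_{\Gm}\omega_n$ is conservative and $t$-exact on $\SH(k)^{\mathrm{eff}}$ \cite[Proposition~4]{Ba17}. Hence so is $\omega_n$.
	
	For $E$ in the heart, $\Omega^n_{\Gm}$ takes the unit of the adjunction between the hearts to the $n$-fold contraction of $\iota_E$. By Theorem~\ref{thm:pi0} the unit is always an epimorphism. The triangle identity and the conservativity of $\omega_n$ then show that $\omega_n$ is fully faithful on the heart. Its image consists of the objects for which the unit is invertible. So (1) follows from Theorem~\ref{thm:pi0} and Lemma~\ref{lem:balanced}(2) and~(3).
	
	For $M\in\HI(k)$ let $E\to M$ be the universal morphism from an object of $\SHs(k)(1)$. Then $\Omega_{\Gm}E=M_{-1}$. Thus $E$ lies in the heart, and $\upi_0(E)$ is balanced if and only if $M$ is. In this case the morphisms $M\leftarrow\upi_0(E)\to\pist(E)$ identify $M_{-1}$, together with its transfers, with the contraction of a stable sheaf. A stable sheaf is itself a contraction, so (A) holds for it by \cite[Theorem~4.27]{Mor12}. This proves (2) and (3).
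\end{proof}

\begin{remark}
	If $k$ is not formally real, then $\GW(F)[\tfrac12]=\Z[\tfrac12]$ for every field $F$ over $k$. So every sheaf of $\Z[\tfrac12]$-modules in $\HI(k)$ is balanced, and (A) and (B) hold after inverting $2$.
\end{remark}

\section{Sheaves which are not balanced}\label{sec:examples}

The simplest instance of the obstruction can be seen topologically.

\begin{example}\label{ex:real}
	Let $k\subset\mathbb{R}$ and $L=k(i)$. The transfers $\tau_{i}$ and $\tau_{-i}$ are induced by two collapse maps $\PP^1\to\T\wedge(\Spec L)_+$, which differ by the Galois involution of the target. The functor $X\mapsto C_*(X(\mathbb{C}),X(\mathbb{R}))$ of relative singular chains is $\A^1$-invariant and satisfies Nisnevich excision, so it extends to $\SHs(k)$.
	
	On $H_2$ each collapse map induces an isomorphism $\Z^2\to\Z^2$, taking the two hemispheres of $\PP^1(\mathbb{C})$ to the two spheres of $S^2\vee S^2$. The two isomorphisms differ by the transposition. Hence $\upi_0(\Gm\wedge(\Spec L)_+)$ is not balanced, and it remains unbalanced after tensoring with $\mathbb{Q}$.
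\end{example}

The next example uses a central extension of a torus by $\mathbf{K}_2$, of the kind classified by Brylinski and Deligne \cite{BD01}.

\begin{theorem}\label{thm:torus}
	If $k$ has a finite extension of even degree, then $\HI(k)$ contains a sheaf which is not balanced.
\end{theorem}
\begin{proof}
	Some finite extension $k'$ of $k$ has a quadratic extension. A sheaf in $\HI(k')$ is a direct summand of the restriction of its pushforward to $\HI(k)$. So we may assume that there is a quadratic extension $L/k$. Let $q\colon\Spec L\to\Spec k$ be the projection, and put
	\[
	R=q_*\Gm,\qquad Q=\operatorname{coker}(N_{L/k}\colon q_*\mathbf{K}_2\to\mathbf{K}_2).
	\]
	Both sheaves belong to $\HI(k)$. The sheaf $Q$ is killed by $2$ and vanishes on $L$-schemes, and $Q_{-1}(F)=F^*/N(L\otimes_kF)^*$.
	
	Let $R\subset\mathrm{GL}_2$ be the regular representation, and embed $R$ into $\SL_3$ by $x\mapsto\mathrm{diag}(N(x),x^{-1})$. Pull back the sheafified Steinberg extension of $\SL$ by $\mathbf{K}_2$ to $R$, and push it out along $\mathbf{K}_2\to Q$. We get a central extension
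	\[
	1\to Q\to M\to R\to1.
	\]
	Its commutator is an element of $Q(R\times R)$. The scheme $R$ is the complement in $\A^2$ of the divisor $N=0$, and the function field of this divisor contains $L$. So the residues of sections of $Q$ along it vanish, and $Q(R\times R)=Q(\A^4)=Q(k)$. Hence the commutator is constant, and therefore trivial. Thus $M$ is abelian, and it is strictly $\A^1$-invariant because $Q$ and $R$ are.
	
	In the notation of \cite[\S9]{Mi71}, the inclusion $\Gm\subset R$ lifts to the element $s\in M_{-1}(k)$ given by $s(a)=h_{12}(a)h_{13}(a)$. By \cite[Lemma~9.7]{Mi71},
	\[
	h_{1j}(ba)=\{b,a\}\,h_{1j}(a)h_{1j}(b),\qquad [h_{12}(b),h_{13}(a)]=\{b,a\}.
	\]
	It follows that $s(ba)-s(b)-s(a)$ is an odd multiple of $\{b,a\}$. By \eqref{eq:action} we get
	\[
	\langle b\rangle s-s=b\in Q_{-1}(F)\qquad\text{for all } b\in F^*.
	\]
	
	Now let $F=k(b)$ be the rational function field, and let $w$ be a generator of $L(b)/F$. Take
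	\[
	m=(1,0)\in\Z^2=R_{-1}(L(b))=M_{-1}(L(b)).
	\]
	Then $\langle b\rangle m=m$. Base change to $L$ shows that $\tau_w(m)$ maps to $(1,1)\in R_{-1}(F)$, so $\tau_w(m)\in s+Q_{-1}(F)$. Units act trivially on $Q_{-1}$. Therefore
	\[
	\langle b\rangle\tau_w(m)-\tau_w(\langle b\rangle m)=\langle b\rangle s-s=b\in F^*/N(L(b)^*).
	\]
	This element is nonzero, because norms have even order at $b=0$.
\end{proof}

Over an algebraically closed field we need a different construction. We detect the defect by the divided square of zero-cycles, which plays the role of the Hopf invariant in the EHP sequence. We use Voevodsky's motives \cite{MVW06} and their homotopy modules \cite{De11}.

\begin{theorem}\label{thm:curve}
	Let $\operatorname{char}k=0$ and let $C$ be the smooth projective model of the curve $y^2=x^5-x-1$. Then $M=\upi_0(\Gm\wedge C_+)$ is not balanced.
\end{theorem}
\begin{proof}
	Let $\pi\colon C^2\to P=\Sym^2C$ be the quotient morphism, and put $F=k(P)$ and $L=k(C^2)$. Let $B_*$ be the cokernel of the morphism induced by $\pi$ on the zeroth homotopy modules of the motives. For a field $K$ we have
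	\[
	B_0(K)=\mathrm{CH}_0(P_K)/\pi_*\mathrm{CH}_0(C^2_K).
	\]
	The tautological class $\beta\in B_0(P)$ vanishes at every field-valued point that lifts to $C^2$. In particular, it vanishes on the diagonal. We show that if $M$ is balanced then $\beta_F$ comes from $B_0(k)$, and then that this is impossible.
	
	\textit{Step 1: a Thom class.} For a $P$-scheme $W$ let $\cQ(W)$ be the cokernel of the morphism of Nisnevich sheaves $\Ztr(W\times_PC^2)\to\Ztr(W)$. On a henselian local scheme both groups split as direct sums, according to the point of $W$ to which an irreducible cycle specializes. Hence $\cQ$ takes open embeddings to monomorphisms, and open covers to exact Mayer--Vietoris sequences. It also takes $\A^1$-homotopies over $P$ to $\A^1$-homotopies.
	
	Put $W=\Sym^2(\A^1\times C)$, let $P\subset W$ be the zero section, and put $\Theta=\cQ(W)/\cQ(W-P)$. Let $v$ and $\lambda$ be the sum and the difference of the two $\A^1$-coordinates. Then $W=\A^1_v\times W'$, where $W'=(\A^1_\lambda\times C^2)/\pm$ contracts onto $P$, and $W^\circ=W'-P$ is smooth. The cover of $W-P$ by $\Gm\times W'$ and $\A^1\times W^\circ$ gives an isomorphism $\Theta\simeq\Phi(P)[2]$ in $\SHs(k)$. Here, for open $U\subset P$,
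	\[
	\Phi(U)=\operatorname{fib}\bigl(\cQ(\Gm\wedge (W^\circ_U)_+)\to\cQ(\Gm\wedge U_+)\bigr),
	\]
	and the smash products denote the usual direct summands.
	
	The morphism $W^\circ\to P$ has a rational section, and dense open embeddings induce surjections on zeroth Suslin homology sheaves. So $\Phi(U)$ is connective. Together with the Mayer--Vietoris property, this shows that $U\mapsto[\Phi(U),B_2]$ is a Zariski sheaf.
	
	Over a small $U$ the covering $\pi$ is given by an equation $z^2=d$. Then $p=\lambda z$ is a function on $W^\circ_U$. Its divisor is smooth and lies over the diagonal, where $\beta$ vanishes. Therefore $\{v,p\}\cdot\beta$ has zero residue and zero specialization along this divisor. So it is a section of $B_2$ over $\Gm\times W^\circ_U$ which vanishes at all field-valued points lifting to $C^2$. It thus defines a morphism $\Phi(U)\to B_2$. Another choice of $z$ changes the section by one pulled back from $\Gm\times U$, and hence does not change this morphism. Gluing, we obtain
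	\[
	\theta\colon\Theta\to B_2[2].
	\]
	The generic fiber of $W$ is $\A^2_F$ with coordinates $(v,p)$. By construction, the composite $\T^{\wedge2}_F\to\Theta\to B_2[2]$ is $\pm\beta_F$.
	
	\textit{Step 2: the divided square.} Put $Y=\A^1\times C$ and $Y'=\Gm\times C$, and consider the sheaves
	\[
	A=\Z[Y]/\Z[Y']\ \subset\ A'=\Ztr(Y)/\Ztr(Y').
	\]
	Let $\varpi\colon Y^2\to W$ be the quotient morphism. For a finite correspondence $\alpha$ to $Y$ put
	\[
	\gamma(\alpha)=\tfrac12\,\varpi_*(\alpha\times\alpha-\Delta_*\alpha).
	\]
	This cycle has integer coefficients, as one checks at a geometric generic point. The operation $\gamma$ commutes with pullbacks, vanishes on graphs, and satisfies
	\[
	\gamma(\alpha+\alpha')=\gamma(\alpha)+\gamma(\alpha')+\varpi_*(\alpha\times\alpha').
	\]
	The last term is zero in $\cQ(W)$. So $\gamma$ induces a homomorphism $\gamma\colon A'/A\to\Theta$.
	
	\textit{Step 3: the defect.} Let $w$ be a generator of $L/F$, let $x\in C(L)$ be the first projection, and let $\mu\in M_{-1}(C)$ be the tautological element. Consider the correspondence
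	\[
	\alpha\colon\quad\A^2_F\longleftarrow\A^2_L\xrightarrow{(t-bw,\ x)}Y.
	\]
	At a point of $\A^2_F-0$ at most one geometric branch meets $0\times C$. Hence the restriction of $\alpha\in A'(\A^2_F)$ to $\A^2_F-0$ is a section of $A$. This section is the collapse map that defines the class $c(bw,x^*\mu)$.
	
	Thus $\alpha$ gives a section of $A'/A$ supported at the origin, i.e.\ a morphism $\bar\alpha\colon\T^{\wedge2}_F\to A'/A$. The first nonzero homotopy sheaf of the $\A^1$-localization of $A$ is $M$, in degree one. So the boundary of $\bar\alpha$ lies in
	\[
	[\T^{\wedge2}_F,A[1]]=M_{-2}(F),
	\]
	and by Definition~\ref{def:defect} it equals $\pm\delta(w,x^*\mu)$. Moreover, $\gamma(\alpha)$ is the graph of a linear isomorphism from $\A^2_F$ onto the generic fiber of $W$. Hence $\theta\gamma\bar\alpha=\pm\beta_F$.
	
	Suppose that $M$ is balanced. By Lemma~\ref{lem:defect}, $\bar\alpha$ lifts to an element of $[\T^{\wedge2}_F,A']=\mathrm{CH}_1(C_F)=\Z$. Every such element is defined over $k$. Hence $\beta_F$ comes from $B_0(k)$.
	
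	\textit{Step 4: the contradiction.} As in \cite{BS83}, we now get a decomposition of the diagonal
	\[
	\Delta_P=(1\times\pi)_*\Xi+P\times z_0+\Xi'
	\]
	up to rational equivalence. Here $\Xi$ is a cycle on $P\times C^2$, $z_0$ is a zero-cycle, and $\Xi'$ does not dominate the first factor. This identity is defined over a field which is finitely generated over $\mathbb{Q}$, so it also holds over $\mathbb{C}$. Consequently
	\[
	\pi^*\colon H^2(P,\Z)/\NS\to H^2(C^2,\Z)/\NS
	\]
	has a retraction $\Xi^*$, which is a morphism of integral Hodge structures.
	
	The polynomial $x^5-x-1$ has Galois group $S_5$, so the Jacobian of $C$ has endomorphism ring $\Z$ over $\mathbb{C}$ \cite{Za00}. Its Hodge group is therefore $\mathrm{Sp}_4$ \cite{MZ99}. Put $V=H^1(C,\Z)$ and let $\psi$ be the polarization. Then $\pi^*$ is the homomorphism
	\[
	\Lambda^2V/\Z\psi\to(V\otimes V)/\Z\psi,\qquad e\wedge e'\mapsto e\otimes e'-e'\otimes e.
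	\]
	Rationally its image has the complement $\Sym^2V_{\mathbb{Q}}$. This Hodge structure is irreducible of dimension $10$, so it has no nonzero morphism to the source, which has rank $5$. Hence $\Xi^*(e\otimes e')=\tfrac12\,e\wedge e'$ for all $e,e'\in V$. This homomorphism is not integral, a contradiction.
\end{proof}

\begin{remark}\label{rem:literature}
	These examples bear on two earlier statements. First, \cite{Fe21} asserts (A) with rational coefficients. Example~\ref{ex:real} shows that subfields of $\mathbb{R}$ have to be excluded.
	
	Second, \cite[Definition~5.11, Corollary~5.44]{Mor12} describes the differentials in the Gersten complex of $M\in\HI(k)$ as transfers of residues taken on normalizations. In Definition~\ref{def:defect} the class $m$ is unramified on the normalization $\A^1_Z$ of $D$, while its Gersten differential is $\delta(w,m)$. So for an unbalanced sheaf this description fails for the differential from codimension one to codimension two. Our arguments do not use the description. These examples do not affect stable sheaves, and Morel's theorem that strongly $\A^1$-invariant sheaves of abelian groups are strictly $\A^1$-invariant has a separate proof in \cite{Ba24}.
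\end{remark}

\end{document}
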